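\documentclass[10pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\dH{\dim_{\mathcal H}}
\def\R{\mathbb R}
\def\e{\epsilon}
\def\G{\mathcal G}
\def\1{\mathbf 1}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Rotations, Gaussian beams and sharp thresholds for pinned simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $d\ge6$ and let $E\subset\R^d$ be a Borel set. We show that if $\dH(E)>d-1$, then the $d$-simplices with vertices in $E$ represent a positive measure set of similarity classes, even when one vertex is held fixed. We also show that, for $k\ge d$, the $(k+1)$-point configurations in $E$ with one point held fixed represent a positive measure set of congruence classes if $\dH(E)>d-\frac{d-1}{k}$. Both thresholds are sharp, with or without the fixed point. The main ingredient is an $L^4(SO(d))$ estimate for the correlation of a bounded function on the sphere with its rotations.
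\end{abstract}

\section{Introduction}
\subsection{Falconer-type problems for simplices}
Falconer (\cite{Fal85}) asked which lower bound on $\dH(E)$ forces the distances between points of $E\subset\R^d$ to fill a set of positive length. The conjectured answer $\frac d2$ was recently confirmed in \cite{OAI26}, a result we do not use. The same question for congruence and similarity classes of simplices has been studied in \cite{EHI13}, \cite{GI12}, \cite{GGIP15}, \cite{GILP15}, and for more than $d+1$ points in \cite{CIMP17}.

For $d$-simplices in $\R^d$, Greenleaf, Iosevich, Liu and Palsson (\cite{GILP15}) proved that
$$\dH(E)>d-1+\frac1{d+1}\qquad\text{and}\qquad \dH(E)>d-1+\frac2{d+1}$$
suffice for similarity and congruence classes, respectively. The spherical averages of Du and Zhang (\cite{DZ19}) lower the second exponent to $\frac{d^3}{d^2+d-1}$. The lower bound in \cite{GILP15} for $d\ge3$ is $d-1$, and the optimal exponents were left open. Simplices with a prescribed vertex, called the pin, are considered in \cite{EHI13}, \cite{IPPS25}, \cite{PSX26}. In particular Pham, Shen and Xue (\cite{PSX26}) handle pinned $(d-1)$-simplices when $\dH(E)>d-1$. The pinned results known to us do not include simplices of full dimension.

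The method of \cite{GILP15}, extended to general groups in \cite{Liu19}, writes the $L^2$ norm of a configuration measure as an integral, over the symmetry group, of a product of correlations $\la\mu,g\mu\ra$. Once a vertex is pinned, the group consists of rotations and possibly dilations about the pin, so one has to understand correlations on the sphere $S=S^{d-1}$.

Let $\Pi_m$ be the projection onto spherical harmonics of degree $m$, and write $gf=f\circ g^{-1}$. Haar measure on compact groups, and invariant measure on their homogeneous spaces, have total mass $1$. Our main estimate is as follows.

\begin{theorem}\label{main}
Let $d\ge6$, let $H$ be a separable Hilbert space and let $f\in L^\infty(S;H)$. For $L\ge1$ and $|c_m|\le1$, put
$$F(g)=\sum_{L/4\le m\le4L}c_m\la\Pi_mf,g\Pi_mf\ra_{L^2(S;H)}.$$
Then for every $\e>0$,
\begin{equation}\label{L4}
\int_{SO(d)}|F(g)|^4\,dg\lesssim_\e L^{-(d-1)+\e}\,\|f\|_2^4\,\|f\|_\infty^4 .
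\end{equation}
\end{theorem}

Schur orthogonality gives only $L^{-(d-2)}$ in place of $L^{-(d-1)+\e}$. The additional power of $L$ is exactly what the applications need. No more can be gained, since a zonal function of frequency $L$ correlates with every rotation that moves its pole by at most $c/L$.

\subsection{Similarity classes}
We say that $x\in\R^d$ \emph{pins a positive measure set of similarity classes of $d$-simplices in $E$} if
$$\{(\lambda g(y_1-x),\dots,\lambda g(y_d-x)):\ y_i\in E,\ g\in O(d),\ \lambda>0\}\subset\R^{d^2}$$
has positive Lebesgue measure. The map to ratios of edge lengths is a submersion off a closed null set. Thus, equivalently, the ratios of edge lengths of the simplices $(x,y_1,\dots,y_d)$ fill a set of positive $\big(\binom{d+1}2-1\big)$-dimensional measure.

\begin{theorem}\label{similar}
Suppose $d\ge6$ and $E\subset\R^d$ is a Borel set with $\dH(E)>d-1$. Then $\mathcal H^{d-1}$-almost every $x\in\R^d$, and in particular some $x\in E$, pins a positive measure set of similarity classes of $d$-simplices in $E$.
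\end{theorem}

A hyperplane contains only degenerate simplices. So the optimal exponent in the similarity problem of \cite{GILP15} is $d-1$ when $k=d\ge6$.

\subsection{Congruence classes}
For $k\ge d$, we say that $x$ \emph{pins a positive measure set of congruence classes of $(k+1)$-point configurations in $E$} if
\begin{equation}\label{orbits}
\{(g(y_1-x),\dots,g(y_k-x)):\ y_i\in E,\ g\in O(d)\}\subset\R^{dk}
\end{equation}
has positive Lebesgue measure. For $k=d$ this says that the vectors of edge lengths fill a set of positive measure in $\R^{\binom{d+1}2}$.

\begin{theorem}\label{congruent}
Suppose $k\ge d\ge6$ and $E\subset\R^d$ is a Borel set with $\dH(E)>d-\frac{d-1}k$. Then $\mathcal H^{d-1}$-almost every $x\in\R^d$, and in particular some $x\in E$, pins a positive measure set of congruence classes of $(k+1)$-point configurations in $E$. The threshold cannot be lowered, even if the pin is allowed to range over $E$.
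\end{theorem}

For $d$-simplices the threshold is $d-1+\frac1d$. For sharpness, let $0<\gamma<1-\frac{d-1}k$, let $q_j$ be a rapidly increasing sequence of integers, and put
$$A=\{a\in[0,1]:\dist(a,q_j^{-1}\mathbb Z)\le q_j^{-1/\gamma}\text{ for all }j\},\qquad E=[0,1]^{d-1}\times A.$$
Then $\dH(A)=\gamma$ (\cite[Theorem 8.15]{FalBook}), so $\dH(E)\ge d-1+\gamma$. For $x\in E$, every point of \eqref{orbits} has the form $(v_i+a_ie)_{i\le k}$ with $e\in S$, bounded $v_i\perp e$, and $a_i\in A-A$. With $r=q_j^{-1/\gamma}$, all such points are covered by $O(r^{-(d-1)(k+1)}q_j^k)$ balls of radius $O(r)$. Their total volume is $O(r^{k-d+1-k\gamma})$, which tends to $0$.

We do not obtain these results for $d\le5$. The restriction comes from Lemma \ref{angles} below.

\medskip
{\bf Notations.} We write $X\lesssim Y$ for $X\le CY$. The constant may depend on $d$, $k$, $\e$, the measures and the pin, but not on the frequency parameters. In bounds such as $O(L^{-N})$, the exponent $N$ is arbitrary.

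\section{Proof of Theorem \ref{main}}
\subsection{Idea of the proof}
We expand $f$ in Gaussian beams, the coherent states of $SO(d)$ (see \cite{Per86}). A beam is concentrated within $\delta\approx L^{-1/2}$ of a great circle, and has an angular momentum $J$ in the Grassmannian of oriented $2$-planes. The integral of $|F|^4$ sees only quadruples of beams whose angular momenta balance. For $SU(2)$ this is the closure condition of Livine and Speziale (\cite{LS07}). After imposing it, we can afford to take absolute values.

The Grassmannian has dimension $2(d-2)$, and the Schur bound corresponds to $\delta^{2(d-2)}$. To gain $\delta^2$, we apply Cauchy--Schwarz so that beam $1$ is paired with beam $2$ in one copy of $f$, and with beam $3$ in the other. What remains is the probability that a random rotation fixing the plane of beam $1$ produces a balanced configuration. This is about $\delta^2$ unless the paired beams are almost parallel, and boundedness of $f$ makes such pairs rare.

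\subsection{Rigorous proof}
Since $|F|\le\|f\|_2^2\le\|f\|_2\|f\|_\infty$, we may assume that $L$ is large. Put $\delta=L^{-1/2+\e}$ with $\e$ small. All degrees $m$ lie in $[L/4,4L]$.

Let $\G\subset\Lambda^2\R^d$ be the set of bivectors $e\wedge e'$ with $e,e'$ orthonormal. Let $\alpha(J,J')$ be the operator norm of the difference of the projections onto the planes of $J,J'\in\G$. It is the sine of their larger principal angle, and $\alpha(J,J')\lesssim|J-J'|$. The following lemma is proved in Section \ref{pfangles}.

\begin{lemma}\label{angles}
Let $d\ge6$, $0<\delta<\frac12$, $\lambda_1,\dots,\lambda_4\in[\frac14,4]$ and $J_1,J_2,J_3\in\G$. Let $h$ be uniformly distributed in the stabilizer $SO(2)\times SO(d-2)$ of $J_1$. Then
$$\mathbb P\big(\dist(\lambda_1J_1+\lambda_2J_2+\lambda_3hJ_3,\ \lambda_4\G)\le\delta\big)\lesssim\frac{\delta^2\log^2(1/\delta)}{(\alpha(J_1,J_2)+\delta)^4\,(\alpha(J_1,J_3)+\delta)^4}.$$
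\end{lemma}

\emph{Step 1: Gaussian beams.} For orthonormal $e,e'$ put $z=(e+ie')/\sqrt2$ and $J_z=e\wedge e'$. Let $e^m_z(\theta)$ be the positive multiple of $(z\cdot\theta)^m$ with $L^2(S)$ norm $1$. Since $z\cdot z=0$, this is a spherical harmonic of degree $m$. Moreover $ge^m_z=e^m_{gz}$ and $\la e^m_z,e^m_w\ra=\la z,w\ra^m$, the last bracket being the Hermitian product on $\mathbb C^d$.

The spherical harmonics of degree $m$ form an irreducible representation of dimension $D_m\approx L^{d-2}$. By Schur's lemma,
$$\Pi_mf=D_m\int f_m(z)\,e^m_z\,dz,\qquad f_m(z)=\int_Sf\,\overline{e^m_z}\in H .$$
The number $a_m(J_z)=D_m^{1/2}\|f_m(z)\|_H$ depends only on $J_z$, and $\int_\G a_m^2=\|\Pi_mf\|_2^2$. Let $b_m(J)$ be the average of $a_m$ over $\{J'\in\G:|J'-J|\le\delta\}$.

We claim that for $J_0\in\G$ and $r\ge\delta$,
\begin{equation}\label{tube}
\sum_m\int_{\alpha(J,J_0)\le r}a_m(J)^2\,dJ\lesssim r^{d-2}\|f\|_\infty^2 .
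\end{equation}
Let $T\subset S$ consist of the points within $2r$ of the plane of $J_0$. It has measure $O(r^{d-2})$. We have $|e^m_z(\theta)|\lesssim L^C(1-t^2)^{m/2}$, where $t$ is the distance from $\theta$ to the plane of $J_z$. So if $\alpha(J_z,J_0)\le r$, replacing $f$ by $f\1_T$ changes $f_m(z)$ by $O(L^{-N}\|f\|_\infty)$. Now \eqref{tube} follows from $\sum_m\|\Pi_m(f\1_T)\|_2^2\le\|f\1_T\|_2^2$. By Jensen's inequality, \eqref{tube} also holds for $b_m$, and $\int b_m^2\le\int a_m^2$.

Define
$$A_{m,m'}=\iint\frac{a_m(J)^2\,a_{m'}(J')^2}{(\alpha(J,J')+\delta)^4}\,dJ\,dJ',$$
and define $B_{m,m'}$ in the same way from $b_m,b_{m'}$. Since $d-2\ge4$, a dyadic decomposition in $\alpha$ and \eqref{tube} give
\begin{equation}\label{AB}
\sum_{m,m'}(A_{m,m'}+B_{m,m'})\lesssim(\log L)\,\|f\|_2^2\,\|f\|_\infty^2 .
\end{equation}

\emph{Step 2: balance of angular momenta.} We have
$$\la\Pi_mf,g\Pi_mf\ra=D_m^2\iint\la f_m(z),f_m(w)\ra_H\,\la z,gw\ra^m\,dz\,dw .$$
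Expanding $F^2\overline F^2$ therefore gives
\begin{equation}\label{expand}
\int|F|^4\,dg\le\sum_{m_1,\dots,m_4}\int|K|\prod_{i=1}^4D_{m_i}\,a_{m_i}(J_{z_i})\,a_{m_i}(J_{w_i})\,dz_i\,dw_i ,
\end{equation}
where
$$K=\int_{SO(d)}\la Z,gW\ra\,dg,\qquad Z=z_1^{\otimes m_1}\otimes z_2^{\otimes m_2}\otimes\bar z_3^{\otimes m_3}\otimes\bar z_4^{\otimes m_4},$$
and $W$ is formed in the same way from the $w_i$. Write $J_i=J_{z_i}$, $\lambda_i=m_i/L$ and
$$M=\lambda_1J_1+\lambda_2J_2-\lambda_3J_3-\lambda_4J_4 .$$
We show that
\begin{equation}\label{K}
|K|\le\1_{\{|M|\le\delta\}}\int_{SO(d)}\prod_{i=1}^4\1_{\{|J_i-gJ_{w_i}|\le\delta\}}\,dg+O(L^{-N}).
\end{equation}

Taking imaginary parts of the matrices below, we see that
$$1-|\la z,w\ra|^2=\tfrac12\|zz^*-ww^*\|_{HS}^2\ge\tfrac14|J_z-J_w|^2 .$$
Hence $|\la Z,gW\ra|\le e^{-cL\delta^2}$ unless $|J_i-gJ_{w_i}|\le\delta$ for all $i$. This proves \eqref{K} when $|M|\le\delta$.

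Suppose $|M|>\delta$, and let $X$ be the antisymmetric matrix corresponding to $M/|M|$. The spectrum of $iX$ lies in $[-1,1]$. Its mean in the state $z$ is $-\la M,J_z\ra/|M|$, and its mean in the state $\bar z$ is the opposite. On the tensor power, $iX$ acts as the sum of its actions on the factors. So its spectral measure in the product state $Z$ is the law of a sum $Y$ of at most $16L$ independent variables in $[-1,1]$, with $\mathbb EY=-L|M|$. The vector $\int gW\,dg$ has norm at most $1$ and is invariant, hence annihilated by $X$. By Hoeffding's inequality,
$$|K|^2\le\mathbb P(Y=0)\le e^{-cL\delta^2}.$$
This proves \eqref{K}.

Insert \eqref{K} in \eqref{expand}, integrate in the $w_i$, and use $D_m\delta^{2(d-2)}\lesssim L^{C\e}$. We obtain
\begin{equation}\label{positive}
\int|F|^4\,dg\lesssim L^{C\e}\sum_{m_1,\dots,m_4}\iint_{|M|\le\delta}\prod_{i=1}^4a_{m_i}(J_i)\,b_{m_i}(g^{-1}J_i)\,dJ_1\cdots dJ_4\,dg+L^{-N}\|f\|_2^8 .
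\end{equation}

\emph{Step 3: Cauchy--Schwarz.} Abbreviate $a_i=a_{m_i}$ and $b_i=b_{m_i}$. Each integral in \eqref{positive} is at most $(UV)^{1/2}$, where
\begin{align*}
U&=\iint_{|M|\le\delta}a_1(J_1)^2\,a_2(J_2)^2\,b_1(g^{-1}J_1)^2\,b_3(g^{-1}J_3)^2,\\
V&=\iint_{|M|\le\delta}a_4(J_4)^2\,a_3(J_3)^2\,b_4(g^{-1}J_4)^2\,b_2(g^{-1}J_2)^2 .
\end{align*}
In $U$, integration in $J_4$ gives $O(\delta^{2(d-2)})$ times the indicator of
$$\dist(\lambda_1J_1+\lambda_2J_2-\lambda_3J_3,\ \lambda_4\G)\le\delta .$$
Substitute $J_3=gJ_3'$ and put $J_1'=g^{-1}J_1$. For fixed $J_1$, the variable $J_1'$ is uniform on $\G$. Given $J_1'$ as well, $g=hg_0$, where $g_0$ is a fixed rotation with $g_0J_1'=J_1$ and $h$ is uniform in the stabilizer of $J_1$. We have $\alpha(J_1,-g_0J_3')=\alpha(J_1',J_3')$. So Lemma \ref{angles}, applied to $J_1,J_2,-g_0J_3'$, gives
$$U\lesssim\delta^{2(d-1)}(\log L)^2A_{m_1,m_2}B_{m_1,m_3}.$$
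In the same way, $V\lesssim\delta^{2(d-1)}(\log L)^2A_{m_4,m_3}B_{m_4,m_2}$. Finally, by Cauchy--Schwarz,
$$\sum_{m_1,\dots,m_4}(A_{m_1,m_2}A_{m_4,m_3})^{1/2}(B_{m_1,m_3}B_{m_4,m_2})^{1/2}\le\Big(\sum_{m,m'}A_{m,m'}\Big)\Big(\sum_{m,m'}B_{m,m'}\Big).$$
Together with \eqref{AB} and \eqref{positive}, this proves \eqref{L4} after renaming $\e$. \qed

\section{Frostman measures}\label{frostman}
Let $d\ge6$ and $d-1<s<\dH(E)$. By Frostman's lemma (\cite{Mat95}), there is a probability measure $\mu$ with compact support in $E$ such that $\mu(B(y,r))\lesssim r^s$ for all $y,r$. There are in fact two such measures with disjoint supports. It therefore suffices to prove Theorems \ref{similar} and \ref{congruent} for $\mathcal H^{d-1}$-almost every $x\notin\supp\mu$.

Put $\pi_x(y)=(y-x)/|y-x|$. We use the following result.

\begin{theorem}[Orponen (\cite{Orp19})]\label{radial}
Let $\mu$ be a compactly supported measure on $\R^d$ with finite $\sigma$-energy, where $d-1<\sigma<d$. For $1<p<2$, the set of $x\notin\supp\mu$ with $(\pi_x)_*\mu\notin L^p(S)$ has Hausdorff dimension at most $2(d-1)-\sigma+\delta(p)$, where $\delta(p)\to0$ as $p\to1$.
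\end{theorem}

Thus we can fix $p>1$ such that $(\pi_x)_*\mu\in L^p(S)$ for $\mathcal H^{d-1}$-almost every $x\notin\supp\mu$.

Let $\mathcal Z=\R\times S$, with measure $dt\,d\theta$. Let $\mu_x$ be the image of $\mu$ under the logarithmic polar coordinates
$$\Phi_x(y)=(\log|y-x|,\ \pi_x(y)).$$
Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\chi_1=\chi$ and $\chi_R(\tau)=\chi(\tau/R)-\chi(2\tau/R)$ for $R=2,4,8,\dots$. For dyadic $R,L\ge1$, let $\Delta_R$ be the Fourier multiplier $\chi_R$ in the variable $t$, and set
$$P_L=\sum_m\chi_L(m)\Pi_m,\qquad u_{R,L}=\Delta_RP_L\mu_x,\qquad Q=\max\{R,L\}.$$
The kernels of $P_L$ and of $\sum_m\chi(m/L)\Pi_m$ are $O(L^{d-1}(1+L|\theta-\theta'|)^{-N})$, see \cite[Section 2.6]{DX13}. In particular these operators are uniformly bounded on $L^1$.

The next lemma says that, seen from a typical pin, $\mu$ has little energy in nearly radial frequencies. Its proof is in Section \ref{pfenergy}.

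\begin{lemma}\label{energy}
For $\mathcal H^{d-1}$-almost every $x\notin\supp\mu$ and every $\e>0$,
\begin{equation}\label{en}
\|u_{R,L}\|_2^2\lesssim Q^{d-s+\e}(L/Q)^2\qquad\text{for all dyadic }R,L\ge1.
\end{equation}
\end{lemma}

From now on, fix a pin $x$ for which \eqref{en} holds and $(\pi_x)_*\mu\in L^p$. We remove heavy directions at a small cost in $L^1$, following the strategy of Guth, Iosevich, Ou and Wang (\cite{GIOW20}). Let $\widetilde P_L=P_{L/2}+P_L+P_{2L}$, with $P_{1/2}=0$. Then $\widetilde P_LP_L=P_L$, and the multiplier of $\widetilde P_L$ takes values in $[0,1]$.

\begin{lemma}\label{split}
Let $\e>0$. There are sets $\Omega_{R,L}\subset S$ such that the functions
$$f_{R,L}=u_{R,L}\1_{\R\times\Omega_{R,L}},\qquad v_{R,L}=\widetilde P_Lf_{R,L},\qquad w_{R,L}=u_{R,L}-v_{R,L}$$
satisfy $\sum_{R,L}\|w_{R,L}\|_1<\infty$ and, for all $\theta\in S$,
\begin{equation}\label{good}
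\int|f_{R,L}(t,\theta)|\,dt\lesssim Q^\e,\qquad\int|f_{R,L}(t,\theta)|^2\,dt\le Q^{2\e}\|u_{R,L}\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $u=u_{R,L}$, and let
$$\varrho(\theta)=\int L^{d-1}(1+L|\theta-\theta'|)^{-d}\,d(\pi_x)_*\mu(\theta').$$
Then $\|\varrho\|_p\lesssim1$ and $\int|u(t,\theta)|\,dt\lesssim\varrho(\theta)$. Let $\Omega=\Omega_{R,L}$ be the set where both $\varrho\le Q^\e$ and $\int|u(t,\theta)|^2\,dt\le Q^{2\e}\|u\|_2^2$. Then \eqref{good} holds. By Chebyshev's inequality, the second condition fails on a set of measure at most $Q^{-2\e}$. Since $w_{R,L}=\widetilde P_L(u\1_{\R\times\Omega^c})$,
$$\|w_{R,L}\|_1\lesssim\int_{\Omega^c}\varrho\le\int_{\varrho>Q^\e}\varrho+Q^\e Q^{-2\e}\lesssim Q^{-\e(p-1)}+Q^{-\e}.$$
This is summable, because each $Q$ arises from $O(1+\log Q)$ pairs $(R,L)$.
\end{proof}

We record the form in which Theorem \ref{main} will be used. We have $|\la\widetilde P_Lf,g\widetilde P_Lf\ra|\le\|f\|_2^2$. Hence for $k\ge4$ and $f\in L^\infty(S;H)$,
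\begin{equation}\label{Lk}
\int_{SO(d)}|\la\widetilde P_Lf,g\widetilde P_Lf\ra|^k\,dg\lesssim L^{-(d-1)+\e}\,\|f\|_2^{2k-4}\,\|f\|_\infty^4 .
\end{equation}
For $L\le2$ this is trivial, and for $L\ge4$ it follows from \eqref{L4}.

\section{Proof of Theorem \ref{similar}}
We begin with a reduction that serves for both applications. The group $\R\times SO(d)$ acts on $\mathcal Z$ by translation in $t$ and rotation in $\theta$, and it preserves the measure. Under $\Phi_x$ this is the action by dilations and rotations about $x$. Consider the two cases
$$G=\R\times SO(d),\ \ G_0=[0,1]\times SO(d)\qquad\text{and}\qquad G=G_0=SO(d).$$
For $u\in L^2(\mathcal Z)$ put
$$\mathcal N(u)=\Big(\int_{G_0^{-1}G_0}|\la u,gu\ra|^k\,dg\Big)^{\frac1{2k}}\lesssim\|u\|_2 .$$

\begin{lemma}\label{criterion}
If $\sum_{R,L}\mathcal N(v_{R,L})<\infty$, then $\{(gz_1,\dots,gz_k):g\in G_0,\ z_i\in\supp\mu_x\}$ has positive measure in $\mathcal Z^k$.
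\end{lemma}

\begin{proof}
For finite complex measures $\sigma_i$ on $\mathcal Z$, define
$$\Theta(\sigma_1,\dots,\sigma_k)=\int_{G_0}g\sigma_1\otimes\dots\otimes g\sigma_k\,dg,\qquad\Theta(\sigma)=\Theta(\sigma,\dots,\sigma).$$
This is multilinear, and its total variation is at most $\prod\|\sigma_i\|$. For $u_i\in L^1\cap L^2$, invariance of Haar measure and H\"older's inequality give the following version of the identity of \cite{GILP15}, \cite{Liu19}:
\begin{equation}\label{group}
\|\Theta(u_1,\dots,u_k)\|_2^2=\int_{G_0}\int_{G_0}\prod_{i=1}^k\la u_i,g^{-1}g'u_i\ra\,dg\,dg'\le\prod_{i=1}^k\mathcal N(u_i)^2 .
\end{equation}
For dyadic $T_0<T$, put
$$\sigma_{T_0}=\mu_x-\sum_{Q>T_0}w_{R,L},\qquad\sigma_{T_0,T}=\sum_{Q\le T}u_{R,L}-\sum_{T_0<Q\le T}w_{R,L}=\sum_{Q\le T}v_{R,L}+\sum_{Q\le T_0}w_{R,L}.$$
As $T\to\infty$, the measures $\sigma_{T_0,T}$ have bounded total variation and converge weakly to $\sigma_{T_0}$. Hence $\Theta(\sigma_{T_0,T})\to\Theta(\sigma_{T_0})$ weakly. By multilinearity and \eqref{group},
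$$\|\Theta(\sigma_{T_0,T})\|_2\le\Big(\sum_{R,L}\mathcal N(v_{R,L})+\sum_{Q\le T_0}\mathcal N(w_{R,L})\Big)^k,$$
which is finite and independent of $T$. So $\Theta(\sigma_{T_0})\in L^2$.

By Lemma \ref{split}, $\Theta(\sigma_{T_0})\to\Theta(\mu_x)$ in total variation as $T_0\to\infty$. Thus $\Theta(\mu_x)$ is an absolutely continuous probability measure. It is carried by the set in the statement.
\end{proof}

Now take $k=d$ and $G=\R\times SO(d)$. Since $\Phi_x$ is a diffeomorphism, Theorem \ref{similar} follows once we verify the hypothesis of Lemma \ref{criterion}. Fix $R,L$, and write $v=v_{R,L}$ and $a=\|u_{R,L}\|_2^2$. Let
$$f_\tau(\theta)=\int e^{-i\tau t}f_{R,L}(t,\theta)\,dt,\qquad F_\tau(g)=\la\widetilde P_Lf_\tau,g\widetilde P_Lf_\tau\ra_{L^2(S)} .$$
The cutoff to $\Omega_{R,L}$ does not involve $t$, so $f_\tau=0$ for $|\tau|>2R$. Also $\|f_\tau\|_\infty\lesssim Q^\e$ by \eqref{good}, and $\int\|f_\tau\|_2^2\,d\tau\lesssim a$. By Plancherel,
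$$\la v,(t,g)v\ra=\frac1{2\pi}\int e^{i\tau t}F_\tau(g)\,d\tau .$$
Apply Hausdorff--Young in $t$, then Minkowski's inequality, \eqref{Lk} with $H=\mathbb C$, and H\"older's inequality on $[-2R,2R]$. This gives
\begin{align*}
\mathcal N(v)^{2d}&\lesssim\Big(\int\|F_\tau\|_{L^d(SO(d))}^{\frac d{d-1}}\,d\tau\Big)^{d-1}\\
&\lesssim Q^{5\e}L^{-(d-1)}\Big(\int_{|\tau|\le2R}\|f_\tau\|_2^{\frac{2(d-2)}{d-1}}\,d\tau\Big)^{d-1}\lesssim Q^{5\e}L^{-(d-1)}R\,a^{d-2}.
\end{align*}
By \eqref{en} and $2(d-2)\ge d-1$,
$$\mathcal N(v)^{2d}\lesssim Q^{C\e}\,Q^{-(d-1)+1+(d-2)(d-s)}=Q^{C\e-(d-2)(s-d+1)}.$$
Since $s>d-1$, the exponent is negative for small $\e$, and $\sum\mathcal N(v_{R,L})<\infty$. \qed

\section{Proof of Theorem \ref{congruent}}
Choose $s>d-\frac{d-1}k$ in Section \ref{frostman}, and take $G=SO(d)$. Regard $f=f_{R,L}$ as a function on $S$ with values in $H=L^2(\R)$. With $a=\|u_{R,L}\|_2^2$, we have $\|f\|_2^2\le a$, and $\|f\|_\infty^2\le Q^{2\e}a$ by \eqref{good}. Therefore \eqref{Lk} and \eqref{en} give
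$$\mathcal N(v_{R,L})^{2k}\lesssim Q^{5\e}L^{-(d-1)}a^k\lesssim Q^{C\e}\,Q^{k(d-s)-(d-1)},$$
where we used $2k\ge d-1$. The exponent is negative for small $\e$. By Lemma \ref{criterion}, the set \eqref{orbits} has positive measure. Sharpness was shown in the introduction. \qed

\section{Proof of Lemma \ref{angles}}\label{pfangles}
Write $\alpha=\alpha(J_1,J_2)$, $\alpha'=\alpha(J_1,J_3)$, $\ell=\log(1/\delta)$ and $J=hJ_3$. The claim is trivial if $\min\{\alpha,\alpha'\}\le\delta$. So assume $\alpha,\alpha'>\delta$. We bound the probability by $C\delta^2\ell^2(\alpha\alpha')^{-4}$.

Let $P$ be the plane of $J_1$, and put $c_t=\sqrt{1-t^2}$. Using principal vectors, we can write
$$J_2=\pm(c_\alpha e_1+\alpha u)\wedge(c_\beta e_2+\beta u'),$$
$$J=\pm y_1\wedge y_2,\qquad y_1=c_{\alpha'}e_1'+\alpha'w,\qquad y_2=c_{\beta'}e_2'+\beta'w'.$$
Here $0\le\beta\le\alpha$ and $0\le\beta'\le\alpha'$, and the signs do not depend on $h$. The pair $e_1,e_2$ is an orthonormal basis of $P$, and $e_1',e_2'$ is its rotation by a uniform angle $\phi$. The pair $u,u'\in P^\perp$ is orthonormal, and $w,w'$ is a uniform orthonormal pair in $P^\perp$, independent of $\phi$. Applying $h^{-1}$ interchanges the roles of $J_2$ and $J_3$, so we may assume $\beta'\le\beta$.

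Let $V$ be the span of $P,u,u'$, and let the subscript $\perp$ denote projection onto $V^\perp$, which has dimension $d-4\ge2$. Let $\vartheta\in[0,\pi]$ be the angle between $u$ and $w$, and put
$$\eta=|w_\perp|,\qquad D=|w_\perp\wedge w'_\perp|,\qquad\Psi=\lambda_1J_1+\lambda_2J_2 .$$
Let $J_2^0$ and $J^0$ be obtained from $J_2$ and $J$ by setting $\beta=\beta'=0$. They differ from $J_2$ and $J$ by $O(\beta)$. Direct computation gives
\begin{equation}\label{model}
|J_2^0\wedge J^0|=\alpha\alpha'|\sin\phi|\sin\vartheta,\qquad\la J_2^0,J^0\ra=\pm(c_\alpha c_{\alpha'}+\alpha\alpha'\cos\phi\cos\vartheta).
\end{equation}

\emph{Consequences of the event.} Suppose that $\Psi+\lambda_3J$ is within $\delta$ of $\lambda_4\G$. Consider its exterior square and its norm. Since $\la J_1,J\ra$ does not depend on $h$, we get
\begin{gather}
\Psi\wedge\Psi+2\lambda_3\Psi\wedge J=O(\delta),\label{pl}\\
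\la J_2,J\ra=c+O(\delta),\label{norm}
\end{gather}
with $c$ independent of $h$. We have $|J_1\wedge J_2|=\alpha\beta$ and $|J_1\wedge J|=\alpha'\beta'$. So \eqref{pl} gives $J_2\wedge J=O(\delta+\beta)$, and by \eqref{model},
\begin{equation}\label{c1}
|\sin\phi|\sin\vartheta\lesssim\frac{\delta+\beta}{\alpha\alpha'}.
\end{equation}

Contracting \eqref{pl} with a unit vector $n\in V^\perp$ gives
\begin{equation}\label{contract}
\Psi\wedge\big(\alpha'(w\cdot n)\,y_2-\beta'(w'\cdot n)\,y_1\big)=O(\delta).
\end{equation}
Write $\Psi=\sigma_1f_1\wedge f_2+\sigma_2f_3\wedge f_4$ with $f_i$ orthonormal and $\sigma_1\ge\sigma_2\ge0$. Then $\sigma_1\lesssim1$ and $\sigma_1\sigma_2=\lambda_1\lambda_2\alpha\beta$. Hence
\begin{equation}\label{lower}
|\Psi\wedge y|\ge\sigma_2|y|\gtrsim\alpha\beta|y|\qquad(y\in\R^d).
\end{equation}
Taking $n$ parallel to $w_\perp$ in \eqref{contract}, we obtain
\begin{equation}\label{c2}
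\eta\le\eta_0:=\min\Big\{1,\frac{C\delta}{\alpha\alpha'\beta}\Big\}.
\end{equation}
Next take $n\perp w'_\perp$ with $|w\cdot n|\ge D$. Then $\alpha'D|\Psi\wedge y_2|\lesssim\delta$. Moreover $\Psi\wedge y_2=\lambda_2J_2^0\wedge e_2'+O(\beta)$ and $|J_2^0\wedge e_2'|=\alpha|\sin\phi|$. By \eqref{lower},
$$\alpha|\sin\phi|\lesssim|\Psi\wedge y_2|+\beta\lesssim\alpha^{-1}|\Psi\wedge y_2|.$$
Therefore
\begin{equation}\label{c3}
D|\sin\phi|\lesssim\frac\delta{\alpha^2\alpha'}.
\end{equation}

We use two elementary facts. First, if a unit vector is uniform in a space of dimension at least $2$, its projection to a nonzero subspace has length at most $z$ with probability $O(z)$. Second, if $X\in[0,1]$ is independent of $\phi$ and $\mathbb P(X\le z)\lesssim z$ for all $z$, then $\mathbb P(X|\sin\phi|\le z)\lesssim\ell z$ for $z\ge\delta$.

Put $\kappa=C_0(\delta+\beta)/(\alpha\alpha')$, where $C_0$ is a large constant.

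\emph{Case 1: $\sin\vartheta\le\kappa$.} Given $w$, the vector $w'$ is uniform on the unit sphere of $P^\perp\cap w^\perp$. The ratio $D/\eta$ is the length of its projection to $V^\perp\cap w^\perp$, which has dimension at least $d-5\ge1$. So \eqref{c3} has conditional probability $O(\ell\delta/(\alpha^2\alpha'\eta))$.

In this case $|w\cdot u'|\le\kappa$. We have
$$\mathbb P(|w\cdot u'|\le\kappa,\ \eta\le z)\lesssim\kappa z^2\qquad(0<z\le1).$$
Indeed, for $z\le\frac12$ we have $\mathbb P(\eta\le z)\lesssim z^{d-4}$, and given $w_\perp$ the pair $(w\cdot u,w\cdot u')$ is uniform on a circle of radius at least $\sqrt3/2$. For $z>\frac12$ the first fact above applies. It follows that
$$\mathbb E\big[\eta^{-1};\ \sin\vartheta\le\kappa,\ \eta\le\eta_0\big]\lesssim\kappa\eta_0\lesssim\frac\delta{(\alpha\alpha')^2},$$
where the last step is checked separately for $\beta\le\delta$ and $\beta>\delta$. By \eqref{c2}, Case 1 contributes $O(\ell\delta^2\alpha^{-4}\alpha'^{-3})$.

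\emph{Case 2: $\sin\vartheta>\kappa$.} If $C_0$ is large, \eqref{c1} forces $|\cos\phi|\ge\frac12$. Write
$$w=\cos\vartheta\,u+\sin\vartheta\,\omega,\qquad w'=b(-\sin\vartheta\,u+\cos\vartheta\,\omega)+w''.$$
Here $\omega$ is uniform on the unit sphere of $P^\perp\cap u^\perp$. Given $\omega$, the pair $(b,w'')$ is uniform on the unit sphere of $\R\times(P^\perp\cap u^\perp\cap\omega^\perp)$. The angle $\vartheta$ is independent of $(\phi,\omega,b,w'')$ and has density proportional to $\sin^{d-4}\vartheta$.

We have $D=\zeta\sin\vartheta$, where $\zeta=|\omega_\perp\wedge w''_\perp|$ does not involve $\vartheta$. As in Case 1, $\mathbb P(\zeta\le z\mid\omega)\lesssim z/|\omega_\perp|$. The angle between $\omega$ and $u'$ has density proportional to the $(d-5)$-th power of its sine, and this sine is $|\omega_\perp|$. Since $d\ge6$, we get $\mathbb E|\omega_\perp|^{-1}\lesssim1$, and so $\mathbb P(\zeta\le z)\lesssim z$.

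Restrict to $\sigma\le\sin\vartheta\le2\sigma$, where $\sigma\in\{\kappa,2\kappa,4\kappa,\dots\}$ and $\sigma\le1$. Then \eqref{c3} implies $\zeta|\sin\phi|\lesssim\delta/(\alpha^2\alpha'\sigma)$. This is a condition on $(\phi,\omega,b,w'')$ alone, and it has probability $O(\ell\delta/(\alpha^2\alpha'\sigma))$.

Fix these variables, with $|\cos\phi|\ge\frac12$. The $\vartheta$-derivative of $\la J_2,J\ra-\la J_2^0,J^0\ra$ is $O(\beta)$. By \eqref{model} and the choice of $\kappa$,
$$|\partial_\vartheta\la J_2,J\ra|\ge\tfrac12\alpha\alpha'\sin\vartheta-C\beta\ge\tfrac14\alpha\alpha'\sigma .$$
So \eqref{norm} confines $\vartheta$ to at most two intervals of length $O(\delta/(\alpha\alpha'\sigma))$. They have probability $O(\sigma^{d-5}\delta/(\alpha\alpha'))$.

Each $\sigma$ thus contributes $O(\ell\delta^2\sigma^{d-6}\alpha^{-3}\alpha'^{-2})$. There are $O(\ell)$ values of $\sigma$, and $d\ge6$, so the lemma follows. \qed

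\section{Proof of Lemma \ref{energy}}\label{pfenergy}
Let $\nu$ be a measure with compact support disjoint from $\supp\mu$, such that $\nu(B(y,r))\lesssim r^{d-1}$. We show that for all small $\e>0$,
\begin{equation}\label{avg}
\int\|u_{R,L}\|_2^2\,d\nu(x)\lesssim Q^{d-s+C\e}(L/Q)^2 .
\end{equation}
This suffices. Indeed, dividing by $Q^\e$ times the right hand side and summing in $R,L$ shows that \eqref{en} holds $\nu$-almost everywhere, for every $\e$. The set of $x\notin\supp\mu$ where \eqref{en} fails for some $\e$ is Borel, and it is null for every such $\nu$. By Frostman's lemma it is $\mathcal H^{d-1}$-null.

We may assume $Q$ is large. Fix a bounded neighborhood $U$ of $\supp\mu$ at positive distance from $\supp\nu$, and put $\rho=(L/Q)^{1/2}$. Choose real functions $\psi_j\in C_0^\infty(U)$, supported in boundedly overlapping balls $B(y_j,\rho)$, with $\sum\psi_j^2=1$ on $\supp\mu$ and with derivatives of order $n$ of size $O(\rho^{-n})$.

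By duality, $\|u_{R,L}\|_2$ is the supremum of $|\int\varphi\,d\mu|$ over
$$\varphi=(\Delta_RP_L\varphi_0)\circ\Phi_x,\qquad\|\varphi_0\|_{L^2(\mathcal Z)}\le1.$$
The following bounds hold in $L^2(U)$, uniformly in $x\in\supp\nu$.
\begin{itemize}
\item[(i)] Derivatives of $\varphi$ of order $n\ge0$ are $O(Q^n)$.
\item[(ii)] If $Y$ is the vector field generating a coordinate rotation about $x$, then $Y^n\varphi=O(L^n)$.
\item[(iii)] If $R\ge2$, then $\varphi=((y-x)\cdot\nabla)^n\varphi_n$ with $\varphi_n=O(R^{-n})$.
\end{itemize}
Put $\Xi_j(x)=\{|\xi|\le Q^{1+\e}\}$ if $L\ge R$, and
$$\Xi_j(x)=\{\xi:\ R^{1-\e}\le|\xi|\le R^{1+\e},\ \ |\xi\wedge(y_j-x)|\le R^{1+2\e}\rho\}\qquad\text{if }L<R.$$
We claim that the Fourier transform of $\psi_j\varphi$ has $L^1$ norm $O(Q^{-N})$ outside $\Xi_j(x)$.

For $|\xi|>Q^{1+\e}$ this follows from (i). Now let $L<R$, so that $L\le R\rho$ and $\rho\ge R^{-1/2}$. For $|\xi|<R^{1-\e}$, integrate by parts using (iii). Each step gains $(|\xi|+\rho^{-1})/R\lesssim R^{-\e}$.

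In the remaining range, $|\xi|\le R^{1+\e}$ and $|\xi\wedge(y_j-x)|>\Lambda:=R^{1+2\e}\rho$. Some $Y$ as in (ii) then satisfies $|Y(\xi\cdot y)|\gtrsim\Lambda$ on $B(y_j,\rho)$, while $Y^n(\xi\cdot y)=O(R^{1+\e})$ for all $n\ge1$. Each integration by parts with $Y$ gains
$$\frac{L+\rho^{-1}}\Lambda+\frac{R^{1+\e}}{\Lambda^2}\lesssim R^{-2\e}.$$
This proves the claim.

Write $\int\varphi\,d\mu=\sum_j\int(\psi_j\varphi)\,\psi_j\,d\mu$. Parseval's identity, the claim and Cauchy--Schwarz give
$$\|u_{R,L}\|_2^2\lesssim\sum_j\int_{\Xi_j(x)}|\widehat{\psi_j\mu}(\xi)|^2\,d\xi+Q^{-N}.$$
If $L<R$ and $\xi\in\Xi_j(x)$, then $x$ lies within $R^{3\e}\rho$ of the line $y_j+\R\xi$. For fixed $j$ and $\xi$, these $x$ have $\nu$-measure
$$O\big((R^{3\e}\rho)^{d-2}\big)=O\big(Q^{C\e}(L/Q)^2\big),$$
since $d-2\ge4$. The last bound is trivial when $L\ge R$. Finally, for $T=Q^{1+\e}$,
$$\sum_j\int_{|\xi|\le T}|\widehat{\psi_j\mu}(\xi)|^2\,d\xi\lesssim T^d\sum_j\int_{B(y_j,\rho)}\mu(B(y,1/T))\,d\mu(y)\lesssim T^{d-s}.$$
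Fubini's theorem now gives \eqref{avg}. \qed

\end{document}
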